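\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Hck}{\mathcal H\mathrm{ck}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spd}{\mathrm{Spd}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\cInd}{c\text{-}\mathrm{Ind}}
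\newcommand{\Mot}{\mathsf{Mot}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathbb X}
\newcommand{\s}{\mathfrak s}
\newcommand{\g}{\widehat{\mathfrak g}}
\newcommand{\pair}[2]{\langle #1\mid #2\rangle}

\title{Independence of $\ell$ for sheaves on $\Bun_G$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every reductive group $G$ over a nonarchimedean local field, we show that the category of $\Qlb$-sheaves on $\Bun_G$, with its stratification and its spectral action, has a model over $\Qb$ that does not depend on $\ell$. This extends Scholze's theorem on semisimple $L$-parameters. It implies that each cohomology group of a moduli space of local shtukas is independent of $\ell$, together with its Weil--Deligne action.
\end{abstract}

\maketitle
\tableofcontents

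\section{Introduction}

Let $G$ be a connected reductive group over a nonarchimedean local field $E$, whose residue field $\mathbb F_q$ has characteristic $p$, and put $k=\overline{\mathbb F}_q$. For every prime $\ell\neq p$, Fargues and Scholze \cite{FS} attach to $G$ a category $\D(\Bun_G,\Qlb)$ of sheaves on the stack of $G$-bundles on the Fargues--Fontaine curve. It is glued from the categories $\D(G_b(E),\Qlb)$ of smooth representations, one for each stratum $i_b:\Bun_G^b\to\Bun_G$. Perfect complexes on the stack $\Par_G$ of $L$-parameters act on it. The categories of representations make sense over $\Qb$, and so does $\Par_G$, viewed as the stack of Weil--Deligne parameters. The gluing and the action, however, are defined by $\ell$-adic cohomology.

Scholze \cite[Theorems 1.1, 1.2]{S} proved that the resulting action of the \emph{functions} on $\Par_G$ on smooth representations of $G(E)$ is independent of $\ell$. Equivalently, the semisimple $L$-parameters are. We prove the same for the category and the action themselves. Fix $\sqrt p\in\Qb$.

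\begin{theorem}\label{thm:main}
There is a compactly generated $\Qb$-linear stable $\infty$-category $\D(\Bun_G,\Qb)$, with a semiorthogonal decomposition into the categories $\D(G_b(E),\Qb)$ and an action of $\Perf(\Par_{G,\Qb})$, that has the following property. For every $\ell\neq p$ and every embedding $\Qb\to\Qlb$, there is a $\Perf(\Par_{G,\Qlb})$-linear equivalence
\[
\D(\Bun_G,\Qb)\otimes_{\Qb}\Qlb\cong\D(\Bun_G,\Qlb)
\]
commuting with $i_b^\ast$ and $i_{b!}$ for all $b\in B(G)$.
\end{theorem}

There is no assumption on $G$, $p$ or the characteristic of $E$. As in \cite{HHS,LH}, we take $\D(\Bun_G,\Qlb)$ to be the $\ell$-adic realization of Scholze's category of motivic sheaves. It is recorded in \cite[Section 1]{HHS} that this is the category $\D_{\mathrm{lis}}$ of \cite{FS}.

\begin{corollary}\label{cor:shtukas}
Let $b\in B(G)$, and let $\mu_1,\ldots,\mu_n$ be conjugacy classes of cocharacters, with reflex fields $E_1,\ldots,E_n$. Consider the compactly supported cohomology of the associated tower of local shtuka spaces $\mathrm{Sht}_K$, with coefficients in the Satake sheaf, as a complex with an action of $G(E)\times G_b(E)\times\prod_j\WD_{E_j}$. It has a model over $\Qb$ that is independent of $\ell$. In particular, for every $i$ and every admissible complex representation $\rho$ of $G_b(E)$, the representations
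\[
\varinjlim_K H^i_c(\mathrm{Sht}_K)\qquad\text{and}\qquad\varinjlim_K\Ext^i_{G_b(E)}(R\Gamma_c(\mathrm{Sht}_K),\rho)
\]
depend, up to isomorphism, neither on $\ell$ nor on the isomorphism $\Qlb\cong\mathbb C$.
\end{corollary}

No alternating sums or semisimplifications are taken here, and the monodromy operators are included. The corollary covers all local Shimura varieties.

\begin{corollary}\label{cor:categorical}
Let $G$ be quasisplit. If the categorical conjecture \cite[Conjecture X.1.4]{FS} holds with $\Qlb$-coefficients (for all Whittaker data) for one prime $\ell\neq p$, then it holds for all $\ell\neq p$.
\end{corollary}

The field $\Qb$ in Theorem~\ref{thm:main} cannot be replaced by the field $\mathbb Q(\sqrt p)$ of Scholze's theorem, nor by any real field; see Remark~\ref{rem:real}. We do not claim that the equivalence is canonical, and we prove nothing about integral or torsion coefficients. As far as we know, the theorem was previously available only where the category has been computed. This is the case for tori \cite{Zou} and, subject to a compatibility with Eisenstein series, for $\mathrm{GL}_n$ and some other $p$-adic groups \cite{HM}.

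Let us describe the proof. Scholze's category is linear over motives over $k$. Numerical motives over $k$ have a fibre functor over $\Qb$, and base change along it defines $\D(\Bun_G,\Qb)$. By work of Andr\'e--Kahn and O'Sullivan \cite{AK,OS}, the $\ell$-adic realization degenerates to the numerical one. If homological and numerical equivalence agree, the degeneration is trivial and the theorem follows at once. (A proof of the Tate conjecture, which would give this, is announced in \cite{Sun}. We have not verified it and do not use it.) Without that conjecture, traces are constant in the degeneration, but individual cohomology groups might jump.

We show that this particular family of categories is constant. The reason is that the motivic Galois group acts on it in a very simple way. Up to Tate twists and passage to the identity component, one can attach a character to each Bernstein block of each $G_b(E)$, in such a way that the group acts on any matrix entry of a Hecke operator or gluing functor through the ratio of the two characters involved. This is Theorem~\ref{thm:gauge}. It is analogous to Lusztig's theorem \cite{Lus} on the Frobenius eigenvalues attached to unipotent representations.

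The proof of Theorem~\ref{thm:gauge} has two parts. On Eisenstein series we argue by induction on Levi subgroups, in the spirit of Hamann--Hansen--Scholze \cite{HHS}. We use the filtration of Braverman--Gaitsgory \cite{BG} to move far out into the dominant cone. There the gluing functors are governed by the Zastava spaces of \cite{BFGM}, whose fibres have Tate cohomology by \cite{S}.

On the remaining, cuspidal, part there is no explicit geometry, and we show instead that Hecke orbits are finite. The input is a commutation relation between a Hecke operator and a class of degree $2$, which appears when two legs collide. It is modelled on the derived Satake equivalence of Bezrukavnikov--Finkelberg \cite{BF} and on Beraldo's action of Hochschild cochains \cite{Ber}, but we prove what we need directly. The relation provides a quantum moment map for the derived centralizer of an $L$-parameter. A dimension count then shows that this centralizer has a dense orbit, with finite stabilizer modulo the centre, on the space of singular directions of Arinkin--Gaitsgory \cite{AG}.

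\section{Basic results}

We collect what we need from \cite{S} and \cite{FS}. Fix $\ell\neq p$, and put $\Lambda=\Qlb$ and $\Mot=\D_{\mathrm{mot}}(k,\Lambda)$. A \emph{realization} is a colimit-preserving $\Lambda$-linear symmetric monoidal functor $r:\Mot\to\mathcal V$, together with a trivialization of $r(\Lambda(1))$. The target will always be the derived category of the quotient of an affine scheme by a pro-reductive group. For a v-stack $Z$, put
\[
\D_r(Z)=\D_{\mathrm{mot}}(Z,\Lambda)\otimes_{\Mot}\mathcal V.
\]
These categories inherit tensor products, pullbacks and $!$-pushforwards, with base change, the projection formula and excision. We write $Y=\Div^1$, and $C$ for a completed algebraic closure of $E$.

\begin{enumerate}[(F1)]
\item \cite[Theorem 3.1]{S} The category $\D_r(\Bun_G)$ is compactly generated, and has a semiorthogonal decomposition into the categories $\D(G_b(E),\Lambda)\otimes\mathcal V$. The functor $i_b^\ast$ has a left adjoint $i_{b\sharp}$, given by pullback and relative homology along $\ast/G_b(E)\leftarrow\mathcal M_b\to\Bun_G$. The functors $i_b^\ast$, $i_{b!}$, $i_{b\sharp}$ preserve compact objects. Put $\pair AB=R\Gamma_c(\Bun_G,A\otimes B)\in\mathcal V$. There is a contravariant involution $\mathbb D$ on compact objects with $\uHom(A,B)=\pair{\mathbb DA}B$.

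\item The dualizing complexes of $\Bun_G^b$ and $\mathcal M_b$ are shifted Tate twists of unramified characters of $G_b(E)$; see \cite{HI} and the remark after \cite[Proposition 2.6]{S}. Hence, up to such twists, $\pair{i_{b!}\sigma}B$ is the complex of coinvariants of $\sigma\otimes i_b^\ast B$, we have $\mathbb Di_{b\sharp}\sigma=i_{b!}\mathbb D\sigma$, and $i_{b\sharp}$ can be computed by $!$-pushforward from $\mathcal M_b$.

\item \cite[Proposition 3.2, Theorem 4.2]{S} We have $\D_r(\Bun_G\times Z)=\D_r(\Bun_G)\otimes_{\mathcal V}\D_r(Z)$ for all $Z$. Also $\D_r(Y)=\D(\WD_E)\otimes\mathcal V$, where $\D(\WD_E)$ is the derived category of representations of the Weil--Deligne group over $\Lambda$. So a sheaf $K$ with bounded support on the local Hecke stack $\Hck_G\to Y$ defines a functor
\[
T_K=h_{2!}(h_1^\ast(-)\otimes K):\D_r(\Bun_G)\to\D_r(\Bun_G)\otimes\D(\WD_E).
\]
Forgetting the action of $\WD_E$ gives an endofunctor, also written $T_K$, which is defined for any $K$ over $\Spd\,C$. It satisfies $\pair{T_KA}B=\pair A{T_{K^t}B}$, where $K^t$ is obtained by exchanging the two bundles.

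\item \cite[Section 5]{S} Let $V\mapsto\mathcal S_V$ be the Satake equivalence and $T_V=T_{\mathcal S_V}$. Call a sheaf on $\Hck_G$ over $\Spd\,C$ \emph{Tate} if it is bounded, universally locally acyclic and mixed Tate. An example is the constant sheaf $1_\lambda$ on a Schubert cell, extended by zero. Tate sheaves are stable under transposition and under constant terms \cite[Theorem 5.6]{S}. With rational coefficients, each is a finite extension of shifted Tate twists of sheaves $\mathcal S_V$ \cite[Proposition 5.5]{S}.

\item \cite[Theorem 6.2]{S} The category $\Perf(\Par_G)$ acts on $\D_r(\Bun_G)$, compatibly with change of $r$. The tautological bundle attached to $V$ acts by $T_V$, compatibly with the $\WD_E$-actions and with fusion. These bundles generate the perfect complexes on each connected component of $\Par_G$. On each stratum, functions on $\Par_G$ act through the Bernstein centre as in \cite{FS}, whatever $r$ is \cite[proof of Corollary 6.3]{S}. In particular, compact objects are supported on finitely many components of $\Par_G$, and the action is compatible with central characters \cite[Theorem I.9.6]{FS}.

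\item If $G\to D$ is a map to a torus, a smooth representation of $D(E)$ defines a sheaf on $\Bun_D$, and hence on $\Bun_G$. Twisting by a character of $D(E)$ commutes with $i_{b\sharp}$ and with the endofunctors $T_K$. Indeed, over $\Spd\,C$ a modification of fixed type identifies two components $\ast/D(E)$ of $\Bun_D$ by the identity of $D(E)$. For basic $b$, every unramified character of $G_b(E)$ arises in this way.
\end{enumerate}

Let $\mathfrak B(G)$ be the set of all Bernstein blocks of all the groups $G_b(E)$. For $\s\in\mathfrak B(G)$, we write $\D_\s$ for its derived category and $\s^\vee$ for the contragredient block. We write $A_\s\in\D_\s\otimes\mathcal V$ for the corresponding component of the stalk of a sheaf $A$. We use Bernstein's theory freely \cite{Ren}. In particular, each block has finite global dimension and a finitely generated projective generator, which can be taken parabolically induced unless the block is supercuspidal.

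\section{Realizations}

The category of numerical motives over $k$ with coefficients in $\Qb$ is semisimple and graded by weight, and is Tannakian after the usual change of signs \cite{Jan,KM}. It is countably generated. So it has a fibre functor $H_{\mathrm{num}}$ over $\Qb$, and every fibre functor over $\Lambda$ is isomorphic to $H_{\mathrm{num}}\otimes\Lambda$. We fix $H_{\mathrm{num}}$ and a basis of its value on the Tate motive.

The compact objects of $\D_{\mathrm{mot}}(k,\Qb)$ form Voevodsky's category \cite{SB}. It has a bounded weight structure whose heart has Chow motives as its homotopy category \cite{Bon}. Exact symmetric monoidal functors out of it are equivalent to additive symmetric monoidal functors out of the heart \cite{Sos,Aok}. Call a graded complex \emph{diagonal} if its $i$-th graded piece has cohomology only in degree $i$. Diagonal complexes form a $1$-category, that of graded vector spaces with the Koszul sign rule. Thus $H_{\mathrm{num}}$ defines a functor $r_{\mathrm{num}}:\D_{\mathrm{mot}}(k,\Qb)\to\D(\Qb)$, and we put
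\[
\D(\Bun_G,\Qb)=\D_{\mathrm{mot}}(\Bun_G,\Qb)\otimes_{\D_{\mathrm{mot}}(k,\Qb),\,r_{\mathrm{num}}}\D(\Qb).
\]
It has a semiorthogonal decomposition and a spectral action, as in (F1) and (F5). Fix an embedding $\Qb\to\Lambda$. The next statement is essentially that of \cite{AK,OS}.

\begin{proposition}\label{prop:degeneration}
There are a connected pro-reductive group $\Gamma$ over $\Lambda$, a subalgebra $\mathcal A\subset\mathcal O(\Gamma)$ stable under left translation, a $\Gamma$-invariant character $\epsilon:\mathcal A\to\Lambda$, and a realization
\[
\tilde r:\Mot\to\mathcal V=\D_{\mathrm{qc}}(\Spec\,\mathcal A/\Gamma)
\]
whose fibre at $1\in\Gamma$ is the $\ell$-adic realization $r_\ell$, and whose fibre at $\epsilon$ is $r_{\mathrm{num}}\otimes\Lambda$.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the category of motives with $\Lambda$-coefficients modulo $\ell$-adic homological equivalence, with signs changed. Cohomology is a faithful tensor functor $H$ on $\mathcal T$. By \cite{AK}, the projection from $\mathcal T$ to numerical motives has an essentially surjective symmetric monoidal section $s$. Choose an isomorphism $H\circ s\cong H_{\mathrm{num}}\otimes\Lambda$. We may adjust it by the weight cocharacter $w$ so that the bases of the Tate lines correspond. Let $\tilde\Gamma$ be the automorphism group of this fibre functor.

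For a representation $U$ of $\tilde\Gamma$, we have $\Hom_{\mathcal T}(1,sU)\subset U$. The matrix coefficients $g\mapsto\langle u^\ast,gu\rangle$ with $u$ in this subspace form a subalgebra $\tilde{\mathcal A}\subset\mathcal O(\tilde\Gamma)$, and
\[
\Hom_{\mathcal T}(sU,sU')=(U^\vee\otimes U'\otimes\tilde{\mathcal A})^{\tilde\Gamma}.
\]
Reduction modulo numerical equivalence defines an invariant character $\epsilon$ of $\tilde{\mathcal A}$. The cocharacter $w$ acts trivially on $\tilde{\mathcal A}$. Hence, writing $U_i$ for the part of weight $i$, the objects $\bigoplus_i(U_i\otimes\tilde{\mathcal A})[-i]$ form a full subcategory of $\D_{\mathrm{qc}}(\Spec\,\tilde{\mathcal A}/\tilde\Gamma)$ equivalent to $\mathcal T$, with its original signs. This gives a symmetric monoidal functor on the heart, and so on $\Mot$.

Its fibre at $\epsilon$ is $r_{\mathrm{num}}\otimes\Lambda$ by construction. To identify the fibre at $1$ we use Frobenius weights, as in \cite{CH}. Compact motives and their morphisms are defined over finite subfields of $k$. Decomposing by the weights of the generalized eigenvalues of Frobenius therefore lifts $r_\ell$ to a symmetric monoidal functor to graded complexes. By Deligne's theorem this lift takes the heart to diagonal complexes. So on the heart it is determined by $H$, and agrees with the fibre at $1$.

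Let $\Gamma\subset\tilde\Gamma$ be the identity component of the kernel of the Tate character, and let $\mathcal A$ be the image of $\tilde{\mathcal A}$ in $\mathcal O(\Gamma)$. It remains to see that $\epsilon$ factors over $\mathcal A$. If $a\in\tilde{\mathcal A}$ vanishes on $\Gamma$, then it vanishes on $\tilde\Gamma^\circ=\Gamma\cdot w(\mathbb G_m)$. So a product of finitely many translates of $a$ is zero, and $\epsilon(a)=0$ by invariance.
\end{proof}

\begin{lemma}\label{lem:nakayama}
With this $\mathcal V$, the functor $\D_\s\to\D_\s\otimes\mathcal V$ is fully faithful. Its image contains every compact object $B$ such that $\Gamma$ acts trivially on $\epsilon^\ast B$.
\end{lemma}

\begin{proof}
The first claim holds because $\mathcal A^\Gamma=\Lambda$. For the second, let $P$ be a finitely generated projective generator of the block. Testing the counit against $P$, it suffices to show that $N=\uHom(P,B)\in\mathcal V$ comes from $\D(\Lambda)$.

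As $B$ is compact, there is a finite-dimensional representation $U$ of $\Gamma$ such that $N$ is a bounded complex of summands of direct sums of copies of $U\otimes\mathcal A$. This is the same as a bounded complex of projective modules over the finite-dimensional algebra $\End(U\otimes\mathcal A)\subset\End_\Lambda(U)$. The map $\epsilon$ from this algebra onto the semisimple algebra $\End_\Gamma(U)$ preserves traces, since they lie in $\mathcal A^\Gamma=\Lambda$. So its kernel consists of nilpotent elements, and is the radical. Replace $N$ by a minimal complex. Then $\epsilon^\ast N$ has zero differential, so only the trivial representation occurs in the terms of $N$.
\end{proof}

\begin{definition}
Let $\X$ be a $\mathbb Q$-vector space. A \emph{graded realization} is a realization $r$ with values in $\X$-graded complexes of $\Lambda$-vector spaces. Given a function $\gamma:\mathfrak B(G)\to\X$, we call $A\in\D_r(\Bun_G)$ \emph{homogeneous} if $A_\s$ is concentrated in $\X$-degree $\gamma(\s)$ for all $\s$. We call $\gamma$ a \emph{gauge} if the functors $T_V$ and $i_{b\sharp}i_b^\ast$ preserve homogeneous sheaves.
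\end{definition}

Tate twists have $\X$-degree $0$, as they are trivialized. Being a gauge is a system of equations of the form $\gamma(\s')-\gamma(\s)=n$. The next three sections prepare the proof of the following result.

\begin{theorem}\label{thm:gauge}
For every $G$ and every graded realization, there is a gauge.
\end{theorem}

\section{Colliding legs}

Until Corollary~\ref{cor:leibniz} we use motivic sheaves with rational coefficients. A point $S\to Y$ is a divisor $S^\sharp$ in the curve $X_S$. Let $\mathbb Z(1)^\sharp=(\mathcal O^\times_{S^\sharp}/(1+\mathcal O_{<1}))[-1]$ be the Tate twist of the untilt, and put $\omega=\mathbb Q(1)^\sharp[2]$. Vector bundles on $S^\sharp$ have Chern classes in $\Hom(1,\omega^i)$. On $Y^2$, with coordinates $(x,y)$, the line bundle $\mathcal O(y)|_x$ is trivialized away from the diagonal $\Delta$. It therefore has a Chern class with supports
\[
\mathrm{cl}:\Delta_\ast1\to\omega_x.
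\]

As $Y$ is smooth \cite[Proposition 2.2]{S}, this amounts to a map from the dualizing complex of $Y$ to $\omega$. That map is an isomorphism. Indeed, it is defined over $\mathbb Z[\frac1p]$, and at a geometric point it is an endomorphism of $\mathbb Z[\frac1p](1)[2]$, hence a number. This number is nonzero modulo $\ell$, because $\mathcal O(1)$ generates $\mathrm{Pic}(X_C)=\mathbb Z$ and so has nonzero Kummer class in $H^2(X_C,\mu_\ell)$. We obtain a trace map $R\Gamma(Y,\omega)\to1$, whose composite with $\mathrm{cl}$ is the identity. Moreover, if $\mathcal S$ is universally locally acyclic over $Y^2$, then $\mathrm{cl}$ identifies $\Delta^\ast\mathcal S$ with $\Delta^!(\mathcal S\otimes\omega_x)$.

Let $f:\mathcal S_W\to\mathcal S_{W'}\otimes\omega^n$ be a map on $\Hck_G$, and let $V$ be another representation. On the Hecke stack with two legs, the fusion product $\mathcal S_{W\boxtimes V}$ is the convolution of $\mathcal S_W$ at $x$ and $\mathcal S_V$ at $y$, in either order. This gives two maps
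\[
f\star1,\ 1\star f:\ \mathcal S_{W\boxtimes V}\to\mathcal S_{W'\boxtimes V}\otimes\omega_x^n.
\]
Away from the diagonal, each is canonically identified with $f\boxtimes1$. By the previous paragraph, the extensions of $f\boxtimes1$ across the diagonal form a torsor under $\Hom(\mathcal S_{W\otimes V},\mathcal S_{W'\otimes V}\otimes\omega^{n-1})$. We define $\{f,V\}$ to be the difference of our two extensions. Thus
\begin{equation}\label{eq:bracket}
f\star1-1\star f=\mathrm{cl}\circ\{f,V\}.
\end{equation}

The bracket is natural in $W$, $W'$ and $V$. It commutes with convolving $f$ by a further Satake sheaf at $x$, and with twisting $V$ by a local system on $Y$. It also satisfies
\[
\{f,V\otimes V'\}=\{f,V\}\otimes1_{V'}+1_V\otimes\{f,V'\}.
\]
To see this, put $V$ and $V'$ both at $y$. The three orders of convolution $W\star V\star V'$, $V\star W\star V'$ and $V\star V'\star W$ give three extensions of the same map, and the consecutive differences are the two terms on the right.

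For $n=1$, the bracket is a map of representations $W\otimes V\to W'\otimes V$. By these properties and Tannaka duality, it is then given by a map $W\otimes W'^\vee\to\g$ of representations, followed by the action of $\g$ on $V$.

\begin{proposition}\label{prop:class}
There is a map $c:\mathcal S_{\g}\to\mathcal S_1\otimes\omega$ such that $\{c,V\}$ is the action map $\g\otimes V\to V$ for all $V$.
\end{proposition}

\begin{proof}
Choose a faithful representation of $G$. Restricting the associated vector bundle to the leg and taking $c_1^2-2c_2$ gives a map $h:\mathcal S_1\to\mathcal S_1\otimes\omega^2$. Put $c_W=\{h,W\}:\mathcal S_W\to\mathcal S_W\otimes\omega$. By duality this corresponds to a map $c'_W:\mathcal S_{W^\vee\otimes W}\to\mathcal S_1\otimes\omega$. The brackets of $c_W$ and of $c'_W$ are given by the same map $\theta:W^\vee\otimes W\to\g$. It suffices to find $W$ for which $\theta$ is surjective. Indeed, we will take $W$ to be a representation of the reductive group $\widehat G\rtimes(\mathbb G_m\times Q)$, where $Q$ is a finite Galois group splitting $G$ and $\mathbb G_m$ accounts for the Tate twist in $\widehat G$. Then $\theta$ has an equivariant section, and $c$ is the composite of $c'_W$ with this section.

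Surjectivity can be checked \'etale locally on $Y$, and brackets can be computed \'etale locally near the diagonal. So we may assume that $G$ is split, with maximal torus $T$. Let $W$ and $V$ be irreducible, with highest weight vectors $v_\lambda$ and $v_\mu$. The component of type $(\lambda,\mu)$ of the two-legged Hecke stack of $T$ maps to the open Schubert cell in the support of $\mathcal S_{W\boxtimes V}$. Over this cell both convolution maps are isomorphisms. So restriction to these components commutes with brackets, and the eigenvalue of $\{c_W,V\}$ on $v_\lambda\otimes v_\mu$ is the iterated bracket $\{\{h,\lambda\},\mu\}$ computed for $T$.

For $T$ we have $h=\sum_\chi c_1(\chi)^2$, where $\chi$ runs over the weights of the faithful representation. A modification of type $\mu$ at $y$ twists the line bundle attached to $\chi$ by $\mathcal O(\langle\chi,\mu\rangle y)$. Hence $\{c_1(\chi),\mu\}=\pm\langle\chi,\mu\rangle$, with a universal sign, by the definition of $\mathrm{cl}$. Expanding the square gives
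\[
\{h,\lambda\}=\pm2\sum_\chi\langle\chi,\lambda\rangle c_1(\chi)+(\text{a class pulled back from }Y).
\]
The last term has zero bracket, so the eigenvalue is $\pm2\sum_\chi\langle\chi,\lambda\rangle\langle\chi,\mu\rangle$.

The element $\theta(v_\lambda^\ast\otimes v_\lambda)$ has weight zero, so it lies in $\widehat{\mathfrak t}=X^\ast(T)_{\mathbb Q}$. Varying $\mu$, we find that it equals $\pm2\sum_\chi\langle\chi,\lambda\rangle\chi$. The weights $\chi$ span $X^\ast(T)_{\mathbb Q}$, so the form $\sum_\chi\chi^2$ is positive definite. If the highest weights of a representation $W$ span $X_\ast(T)_{\mathbb Q}$, the image of $\theta$ therefore contains $\widehat{\mathfrak t}$. Being $\widehat G$-stable, it is all of $\g$.
\end{proof}

Let $\mathcal L=R\Gamma(\WD_E,\g)\in\Perf(\Par_G)$, with $\WD_E$ acting through the universal parameter. Let $\mathcal P$ be the class of finite direct sums of shifts of tensor products of complexes of the form
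\[
V\qquad\text{or}\qquad R\Gamma(\WD_E,V\otimes\rho),
\]
where $V$ is a representation of the $L$-group and $\rho$ is a finite-dimensional representation of $\WD_E$. By local Tate duality, $\mathcal P$ is closed under duals. Each $F\in\mathcal P$ carries an action map $a_F:\mathcal L\otimes F\to F$. It is given by $\mathcal L\to\g$ on complexes of the first kind, by the cup product on those of the second kind, and by the Leibniz rule on tensor products.

\begin{corollary}\label{cor:leibniz}
For any realization $r$, there is a natural transformation $\mu_A:\mathcal L\ast A\to A$ on $\D_r(\Bun_G)$ such that, for all $F\in\mathcal P$,
\[
\mu_{F\ast A}-F\ast\mu_A=a_F\ast A
\]
as maps $(\mathcal L\otimes F)\ast A\to F\ast A$ in the homotopy category.
\end{corollary}

\begin{proof}
We have $\mathcal L\ast A=R\Gamma(Y,T_{\g}A)$. Define $\mu_A$ by applying $c$ and then the trace. Convolution of kernels corresponds to composition of Hecke operators, and fusion gives the commutativity constraint of the spectral action. So, after changing the sign of $c$ if necessary, \eqref{eq:bracket} says that $c_{T_VA}-T_V(c_A)$ is the action map followed by $\mathrm{cl}$, as a map of sheaves on $\Bun_G\times Y^2$. Integrate over $x$. As the trace cancels $\mathrm{cl}$, we obtain the asserted identity for $F=V$, as an identity of sheaves on $\Bun_G\times Y$. Forgetting the $\WD_E$-action gives the first kind of complex. Tensoring with $\rho$ and integrating over $y$ gives the second. The identity for $F\otimes F'$ follows by applying those for $F$ and $F'$ in turn.
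\end{proof}

\section{Cuspidal sheaves}

Fix a graded realization $r$. Let $\Sigma\subset\mathfrak B(G)$ be a set of supercuspidal blocks on basic strata. Let $\mathcal C\subset\D_r(\Bun_G)$ consist of the sheaves $A$ with $A_\s=0$ for $\s\notin\Sigma$. Each connected component of $\Bun_G$ has exactly one basic stratum, which is open, so $\mathcal C$ is the product of copies of the categories $\D_\s$, indexed by $\Sigma\times\X$. An \emph{irreducible object} of $\mathcal C$ is an irreducible representation in one of these factors.

In this section we assume that $\mathcal C$ is stable under all $T_V$. Then $\D_{\mathrm{qc}}(\Par_G)$ acts on $\mathcal C$ by (F5).

\begin{proposition}\label{prop:finite}
Let $\pi\in\mathcal C$ be irreducible. Every $T_V\pi$ is a finite direct sum of shifts of irreducible objects. As $V$ varies, only finitely many irreducible objects on the same stratum as $\pi$ occur in these sums.
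\end{proposition}

\begin{proof}
\emph{Step 1: Semisimplicity.} Let $\Xi$ be the lattice of elements $\lambda(\varpi)$, where $\varpi$ is a fixed uniformizer and $\lambda$ runs over the cocharacters of the split centre of $G$. Let $e$ be its rank. By (F5) there is a map $\Lambda[\Xi]\to\mathcal O(\Par_G)$ through which $\Xi$ acts on $\mathcal C$ in the natural way. Let $\chi$ be the character of $\Xi$ on $\pi$, and put $\mathcal O_\chi=\mathcal O\otimes^{\mathbb L}_{\Lambda[\Xi]}\chi$.

A supercuspidal block of $J=G_b(E)$ has global dimension $e$. It has a projective generator $P=\cInd_{J^1}^J\pi^1$, where $J^1$ is generated by the compact subgroups and $\pi^1$ is an irreducible compact representation. This $P$ is free over $\Lambda[\Xi]$, and $\mathcal O_\chi\ast P$ is semisimple of finite length. So the category of $\mathcal O_\chi$-modules in $\mathcal C$ has orthogonal compact generators $\mathcal O_\chi\ast P$, whose endomorphism rings are semisimple and in degree $0$. It is therefore a product of copies of $\D(\Lambda)$, and $\pi$ lifts to a simple object of it. The forgetful functor to $\mathcal C$ is linear over $\D_{\mathrm{qc}}(\Par_G)$. We conclude:
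\begin{enumerate}[(a)]
\item For every $F\in\D_{\mathrm{qc}}(\Par_G)$, the object $F\ast\pi$ is a direct sum of shifts of irreducible objects.
\item If $F$ is an algebra and $F\ast\pi\neq0$, then the unit map $\pi\to F\ast\pi$ is split injective.
\end{enumerate}
For (b), note that the unit map is nonzero, since it becomes split injective after applying $F\ast-$. As $T_V\pi$ is compact, (a) gives the first assertion.

\emph{Step 2: The derived centralizer.} For $B\in\mathcal C$, define $R_B\in\D_{\mathrm{qc}}(\Par_G)$ by $\Hom(F,R_B)=\Hom(F\ast\pi,B)$. As $\pi$ is compact, $R_{F\ast B}=F\otimes R_B$. The object $R=R_\pi$ is a nonzero algebra, and $R_B$ is a right $R$-module. Choose a geometric point $z$ of $\Par_G$ with $z^\ast R\neq0$. Enlarging $\Lambda$ affects neither the statement nor Step 1, so we may assume that $z$ is a $\Lambda$-point. By (b), $\pi$ is a retract of $z_\ast\Lambda\ast\pi$. Hence, if $\pi'$ occurs in some $T_V\pi$, then $R_{\pi'}$ is a retract of $z_\ast N$ for a complex of vector spaces $N$.

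Put $F(z)=H^\ast(z^\ast F)$. This is a tensor functor to graded vector spaces. As in \cite{BC}, we regard $F(z)$ as a comodule over the graded Hopf algebra $(z_\ast\Lambda)(z)$. This is the ring of functions on a graded algebraic supergroup $\mathbf S$, the loop group of $\Par_G$ at $z$. All representations of $\mathbf S$ below are graded.

The stack $\Par_G$ is a local complete intersection which agrees with the derived stack of parameters, and its tangent complex is $\mathcal L[1]$ \cite[Section VIII.2]{FS}. Its loop group is thus the derived centralizer of $z$. We use the standard description of such groups (compare \cite{Hen}). We have $\mathbf S=S\ltimes\mathbf S_+$, where $S\subset\widehat G$ is the ordinary centralizer. The Lie superalgebra of $\mathbf S$ is
\[
\mathfrak L=\mathcal L(z)=H^\ast(\WD_E,\g_z),
\]
with the cup product as bracket, and $\mathbf S_+$ is unipotent with Lie algebra $\mathfrak L^1\oplus\mathfrak L^2$. For $F\in\mathcal P$, the action of $\mathfrak L$ on $F(z)$ is induced by $a_F$.

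The representation $(z_\ast N)(z)$ is cofree. So if $M$ is a retract of some $z_\ast N$, then $M(z)$ is an injective representation of $\mathbf S$, and
\begin{equation}\label{eq:injective}
\Hom^\ast(F,M)=\Hom^\ast_{\mathbf S}(F(z),M(z))\qquad\text{for all }F.
\end{equation}
This applies in particular to $R$. We put $\mathbf R=R(z)$, so that $\mathbf R^{\mathbf S}=\Ext^\ast(\pi,\pi)$.

\emph{Step 3: The moment map.} The map $\mu_\pi$ defines $\mathcal L\to R$, and hence an equivariant map $\mu:\mathfrak L\to\mathbf R$. We claim that
\begin{equation}\label{eq:moment}
[\mu(a),x]=a\cdot x\qquad(a\in\mathfrak L,\ x\in\mathbf R),
\end{equation}
where the left side is the supercommutator. Let $F\in\mathcal P$, and let $f:F\to R$ correspond to $f:F\ast\pi\to\pi$. The product $\mu\cdot f$ is $\mu_\pi\circ(\mathcal L\ast f)$, which equals $f\circ\mu_{F\ast\pi}$ by naturality. The product $f\cdot\mu$ is $f\circ(F\ast\mu_\pi)$. So Corollary~\ref{cor:leibniz} gives \eqref{eq:moment} for $x$ in the image of $F(z)$.

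These images cover $\mathbf R$. Indeed, let $V$ be a faithful representation of the $L$-group. Then $S$ acts faithfully on $V_z$. Also $\mathfrak L$ acts faithfully on $H^\ast(\WD_E,V_z\otimes V_z^\vee)$, as one sees on the identity element, since $\g$ is a direct summand of $\End(V)$. So $\mathbf S$ acts faithfully on $F(z)$ for some $F\in\mathcal P$, and every finite-dimensional representation of $\mathbf S$ is a subquotient of $F(z)$ for some $F\in\mathcal P$. By injectivity of $\mathbf R$ and \eqref{eq:injective}, every finite-dimensional subrepresentation of $\mathbf R$ lies in the image of some $f$.

\emph{Step 4: An abelian ideal.} Let $I\subset\WD_E$ be the kernel of the map to $\mathbb Z$. It has cohomological dimension $1$. By the Hochschild--Serre spectral sequence,
\[
\mathfrak a=H^1(\mathbb Z,H^\ast(I,\g_z))\subset\mathfrak L
\]
is an $S$-stable abelian ideal, and $\mathfrak L/\mathfrak a=H^0(\mathbb Z,H^\ast(I,\g_z))$. An automorphism of a finite-dimensional space has invariants and coinvariants of the same dimension. Hence
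\[
\dim\mathfrak a^1=\dim S,\qquad\mathfrak a^2=\mathfrak L^2,\qquad\dim\mathfrak L^1/\mathfrak a^1=\dim\mathfrak L^2.
\]
Let $Z=Z(\widehat G)^{W_E}$. Its Lie algebra $\mathfrak z$ has dimension $e$ and is canonically a direct factor of $\g$. Accordingly $\mathfrak a=\mathfrak z[-1]\oplus\mathfrak a'$, with $\mathbf S$ acting trivially on the first summand, and $\dim\mathfrak a'^1=\dim S/Z$.

By \eqref{eq:moment}, $\mu$ extends to an equivariant algebra map $\mu:\Sym\,\mathfrak a\to\mathbf R$, where $\Sym$ is meant in the graded sense. We claim that this map is injective. Let $(a_j)$ be a homogeneous basis of $\mathfrak a$. As a scheme with an action of $\exp\mathfrak a$, the group $\mathbf S$ is the product of $\exp\mathfrak a$ and another scheme. So there are $t_i\in\mathcal O(\mathbf S)$ with $a_j\cdot t_i=\delta_{ij}$. As $\mathbf R$ is injective, there is an equivariant map $\mathcal O(\mathbf S)\to\mathbf R$ sending $1$ to $1$. The images $x_i$ of the $t_i$ satisfy $[\mu(g),x_i]=\pm\mu(\partial g/\partial a_i)$ for all $g\in\Sym\,\mathfrak a$, by \eqref{eq:moment}. Thus the kernel is stable under all partial derivatives. It does not contain $1$, so it is zero.

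\emph{Step 5: Subrepresentations generate.} We claim that
\begin{equation}\label{eq:division}
\mu(U)\mathbf R=\mathbf R\qquad\text{for every nonzero subrepresentation }U\subset\Sym\,\mathfrak a'.
\end{equation}
Let $\delta\in\Ext^e(\pi,\pi)$ be the image under $\mu$ of a generator of the top exterior power of $\mathfrak z$ in $\Sym(\mathfrak z[-1])$. By Step 4, $\delta\mu(U)\neq0$. Embed $\mathbf R/\mu(U)$ into a cofree representation $(z_\ast N)(z)$. By \eqref{eq:injective}, the resulting map from $\mathbf R$ comes from a map $R\to z_\ast N$. Let $f:F\to R$ be its fibre. Then $F(z)$ has image $\mu(U)$, so $\delta\circ f\neq0$.

View $f$ as a map $F\ast\pi\to\pi$, and decompose the source by (a). If no component of $f$ were an isomorphism, all nonzero components would lie in $\Ext$ groups of positive degree. They would then be killed by $\delta$, as the global dimension is $e$. So $f$ has a section. This is a global section of $F\otimes R$ that maps to $1$ under $F\otimes R\to R\otimes R\to R$. Taking the fibre at $z$ proves \eqref{eq:division}.

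\emph{Step 6: A dense orbit.} By \eqref{eq:division}, no nonzero subrepresentation of $\Sym\,\mathfrak a'$ generates a nilpotent ideal. Consider the subrepresentation generated by the top exterior power of $\mathfrak a'^1$. This line is stable under $S$, and $\mathfrak a$ acts trivially on $\Sym\,\mathfrak a'$. The space $\mathfrak L^1/\mathfrak a^1$ acts by anticommuting operators, each of which lowers the exterior degree by one. So this subrepresentation lies in exterior degrees at least $\dim S/Z-\dim\mathfrak L^2$. As it is not nilpotent,
\begin{equation}\label{eq:dimension}
\dim S/Z\leq\dim\mathfrak L^2.
\end{equation}

Now let $\mathcal B=\Sym\,\mathfrak L^2$, on which $\mathbf S_+$ acts trivially. If $g\in\mathcal B$ is a nonzero homogeneous semi-invariant of $S$, then $\mu(g)$ is invertible. Indeed, it has a right inverse by \eqref{eq:division}. The kernel of left multiplication by $\mu(g)$ is stable under $\mathbf S_+$. If it were nonzero, it would contain a nonzero $\mathbf S_+$-invariant element $x$. By \eqref{eq:moment}, $x$ commutes with $\mu(g)$, so $x\mu(g)=0$ and $x=0$.

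Suppose that $S$ has no dense orbit on $\Spec\,\mathcal B$. By Rosenlicht's theorem there is a nonconstant invariant rational function. Writing it in lowest terms and taking homogeneous components, we find linearly independent homogeneous semi-invariants $g,g'$ with the same character. Then $\mu(g')\mu(g)^{-1}$ is a homogeneous element of $\Ext^\ast(\pi,\pi)$, so it is a scalar or nilpotent. Hence $\mu(g'-tg)$ is nilpotent for some $t\in\Lambda$, contradicting Step 4.

So there is a dense orbit $S/S_\eta$. By \eqref{eq:dimension}, the group $S_\eta/Z$ is finite. The orbit is then affine, so it is the nonvanishing locus of a homogeneous semi-invariant $g$. We obtain an $S$-equivariant algebra map
\[
\mathcal O(S/S_\eta)=\mathcal B[1/g]\to\mathbf R^{\mathbf S_+}.
\]

\emph{Step 7: Finiteness.} Choose a representation $V_0$ of $\widehat G/Z$ that contains every irreducible representation of the finite group $S_\eta/Z$. Let $\pi'$ occur in some $T_V\pi$ and lie on the same stratum as $\pi$. For irreducible $V$, the operator $T_V$ shifts $\pi_0\Bun_G=X^\ast(Z)$ by the central character of $V$. So $Z$ acts trivially on $R_{\pi'}$.

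By \eqref{eq:injective}, $R_{\pi'}(z)\neq0$, and hence $R_{\pi'}(z)^{\mathbf S_+}\neq0$. The latter is an $S$-equivariant module over $\mathcal O(S/S_\eta)$. It is therefore induced from a nonzero representation of $S_\eta$ that is trivial on $Z$. By Frobenius reciprocity and \eqref{eq:injective},
\[
\Hom^\ast(T_{V_0}\pi,\pi')=\Hom_S^\ast(V_0,R_{\pi'}(z)^{\mathbf S_+})\neq0.
\]
There are no extensions between distinct irreducible supercuspidal representations, so $\pi'$ is one of the finitely many constituents of $T_{V_0}\pi$.
\end{proof}

\begin{corollary}\label{cor:cuspidal}
There is a function $\gamma:\Sigma\to\X$ such that all $T_V$ preserve the homogeneous objects of $\mathcal C$.
\end{corollary}

\begin{proof}
Let $\pi$ be irreducible in the block $\s$, in $\X$-degree $0$. Write $\s\xrightarrow{n}\s'$ if some $T_V\pi$ has a constituent in $\s'$ of $\X$-degree $n$. By (F6) this does not depend on $\pi$. As $T_VT_{V'}=T_{V\otimes V'}$, these arrows compose and their labels add. As $T_V$ is adjoint to $T_{V^\vee}$, an arrow $\s\xrightarrow{n}\s'$ gives an arrow $\s'\xrightarrow{-n}\s$. A loop $\s\xrightarrow{n}\s$ yields constituents of all the $\X$-degrees $n,2n,3n,\ldots$, so $n=0$ by Proposition~\ref{prop:finite}. Hence there is a function $\gamma$ with $\gamma(\s')-\gamma(\s)=n$ for every arrow.

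Then $T_V$ takes homogeneous irreducible objects to homogeneous objects. Let $P$ be the projective generator of a block $\s'$, placed in an $\X$-degree other than $\gamma(\s')$. The compact object $T_{V^\vee}P$ has no nonzero map to any shift of a homogeneous irreducible object, so its homogeneous part vanishes. Thus $\Hom(P,T_VA)=0$ for every homogeneous $A$.
\end{proof}

\section{Eisenstein series}

We keep the graded realization $r$, and assume that $G$ is quasisplit. Fix a maximal split torus $T_0$, its centralizer $T$, and a Borel subgroup containing $T$. Let $W$ be the relative Weyl group. All parabolic and Levi subgroups below are defined over $E$ and contain $T$. For $P=MU$ we use the unnormalized functor
\[
\Eis_P=\mathfrak p_!\mathfrak q^\ast,\qquad\Bun_M\xleftarrow{\mathfrak q}\Bun_P\xrightarrow{\mathfrak p}\Bun_G.
\]
By base change, these functors are transitive.

We write $\nu(\mathcal E)\in X_\ast(T_0)_{\mathbb Q}$ for the dominant Harder--Narasimhan point of a bundle, with $\mathcal O(1)$ of slope $1$. These points, for $G$ and all its Levi subgroups, lie in a fixed lattice. We write $\alpha^+$ for the dominant conjugate of $\alpha$, and $\leq$ for the dominance order. A modification of type $\lambda$ of a torus bundle adds $\lambda$ to its slope.

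\begin{lemma}\label{lem:slopes}
Let $c\in B(M)$ be basic, of slope $\alpha$, with image $b\in B(G)$.
\begin{enumerate}[\rm(i)]
\item If $P$ is standard, $\Eis_Pi_{c!}\sigma$ is supported on finitely many strata, all of which satisfy $\alpha\leq\nu\leq\alpha^+$.
\item If $\alpha$ is positive on the roots of $U$, then $\Eis_Pi_{c!}=i_{b!}$. If it is negative on them, then $\Eis_Pi_{c!}=i_{b\sharp}$ up to a shift and an unramified twist. If $\alpha$ is central in $G$, then $\Eis_Pi_{c!}$ is unnormalized parabolic induction to $G_b(E)$, followed by $i_{b!}$. Every parabolic subgroup of a basic $G_b$ arises in this way, up to conjugacy.
\item If $\mathcal E'$ is a modification of $\mathcal E$ of type at most $\lambda$, with $\lambda\in X_\ast(T_0)$ dominant, then $\nu(\mathcal E')\leq\nu(\mathcal E)+\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard; compare \cite[Section 2]{HHS}. Let $\mathbf V$ be a representation of $G$ with Galois-invariant highest weight $\chi$. The largest slope of $\mathbf V_{\mathcal E}$ is $\langle\chi,\nu(\mathcal E)\rangle$. In (i), $\mathbf V_{\mathcal E}$ has a filtration whose graded pieces are semistable of slope at most $\langle\chi,\alpha^+\rangle$, and whose first step has slope $\langle\chi,\alpha\rangle$. In (iii), $\mathbf V_{\mathcal E'}\subset\mathbf V_{\mathcal E}(\langle\chi,\lambda\rangle x)$, where $x$ is the leg. This proves the inequalities. In the three cases of (ii), the preimage of the stratum $c$ in $\Bun_P$ is $\Bun_G^b$, the chart $\mathcal M_b$, and the classifying stack of a parabolic subgroup of $G_b(E)$, respectively. Now use (F2).
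\end{proof}

\begin{lemma}\label{lem:filtration}
Let $K$ be a Tate sheaf on $\Hck_G$. Then $T_K\Eis_P$ has a finite filtration with graded pieces $\Eis_PT_{K_\theta}$. Here the $K_\theta$, for $\theta\in\pi_1(M)$, are the components of the constant term of $K$; they are Tate sheaves on $\Hck_M$.
\end{lemma}

\begin{proof}
This is the argument of \cite{BG}. By base change, $T_K\Eis_P\sigma$ is a $!$-pushforward from the stack of modifications $\mathcal E\dashrightarrow\mathcal E'$ together with a $P$-reduction of $\mathcal E$. The components $\Gr_P^\theta$ stratify $\Gr_G$ \cite[Section VI.3]{FS}, and finitely many meet the support of $K$. They stratify our stack by the stacks of modifications $\mathcal E_P\dashrightarrow\mathcal E'_P$ of $P$-bundles of degree $\theta$.

Via $\mathcal E'_P$, such a stratum is a $\Gr_P^\theta$-bundle over $\Bun_P$. It maps to the $\Gr_M^\theta$-bundle of modifications of the $M$-bundle underlying $\mathcal E'_P$, and $\sigma$ is pulled back from there. The pushforward of $K$ along this map comes from the $L^+P$-equivariant sheaf $K_\theta$ on $\Gr_M$. The pro-unipotent group $L^+U$ acts trivially on $\Gr_M$, so this sheaf descends to $\Hck_M$. It is Tate by (F4). The projection formula and base change finish the proof.
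\end{proof}

Let $P^-=MU^-$ be the opposite parabolic, and let $\chi$ be the character $\det\mathfrak u$ of $M$. The function
\[
f(g)=\det(\mathfrak u\xrightarrow{\mathrm{Ad}\,g}\mathfrak g\to\mathfrak g/\mathfrak p^-=\mathfrak u)
\]
on $G$ has nonvanishing locus $U^-MU$, and $f(u^-mu)=\chi(m)$. A point of $\Bun_P\times_{\Bun_G}\Bun_{P^-}$ is a map from the curve to $P^-\backslash G/P$, so $f$ defines a section of a line bundle on the curve. Let $\mathcal Z^n$ be the open substack where this section is fibrewise nonzero and has degree $n$. This is the open Zastava space of \cite{BFGM}. It has two projections $p_1,p_2$ to $\Bun_M$.

\begin{lemma}\label{lem:zastava}
Let $\gamma:\mathfrak B(M)\to\X$ be a function such that all $T_V$ preserve homogeneous sheaves on $\Bun_M$. Then $p_{1!}p_2^\ast$ also preserves them.
\end{lemma}

\begin{proof}
The zero divisor of $f$ defines a map from $\mathcal Z^n$ to the space $Y^{(n)}$ of divisors of degree $n$. Away from this divisor, the curve maps to the open substack $\ast/M$ of $P^-\backslash G/P$. So the two $M$-bundles are modifications of each other along the divisor. By Beauville--Laszlo gluing, $\mathcal Z^n$ is the pullback to the global Hecke stack of $M$ of the analogous space over the completion along the divisor.

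The map $Y^n\to Y^{(n)}$ is proper, and its geometric fibres are orbits of the symmetric group. So the constant sheaf is a direct summand of its direct image, and we may pull back to $Y^n$. Stratify $Y^n$ by diagonals. A stratum is the complement $Y^{m,\circ}$ of all diagonals in some $Y^m$, with divisor $\sum n_ix_i$. Over it the local space is a product over the points $x_i$. The contribution of the stratum is therefore
\[
R\Gamma_c(Y^{m,\circ},T_{K_{n_1}}\cdots T_{K_{n_m}}(-)),
\]
where $K_n$ is the $!$-pushforward to $\Hck_M$ of the constant sheaf on the local space for the divisor $nx$.

Suppose that each $K_n$ is Tate over $\Spd\,C$. By (F4), the composite of Hecke operators then takes homogeneous sheaves to homogeneous sheaves with an action of $\WD_E^m$. By excision, $R\Gamma_c(Y^{m,\circ},-)$ is built from restrictions to diagonals and cohomology groups of $\WD_E$. These operations preserve the $\X$-degree, and the lemma follows.

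It remains to show that $K_n$ is Tate. Let $\xi$ be a uniformizer of $B^+_{\mathrm{dR}}(C)$, and let $o\in\Gr_G$ be the base point. The fibre of the local space over $m\in LM$ is empty unless $\chi(m)$ has valuation $n$. In that case it is
\[
L^+U^-\backslash(L^+G\cap LU^-\,m\,LU)/L^+U=m\,LU\,o\cap LU^-o\subset\Gr_G,
\]
via $u^-mu\mapsto mu\,o$. Let $\lambda\in X_\ast(T_0)$ be central in $M$ and very positive on the roots of $U$, compared with $n$. We claim that
\begin{equation}\label{eq:cell}
m\,LU\,o\cap LU^-o=m\,LU\,o\cap\xi^\lambda L^+G\,\xi^{-\lambda}o.
\end{equation}
This shows that $K_n$ is a translate of a sum of components of the constant term of $1_{-\lambda}$, which is Tate by (F4).

Both sides of \eqref{eq:cell} are locally closed, so we can compare geometric points. Let $u^-mu\in L^+G$. The coordinates of $u^-$ are values of functions in $\mathcal O(G)[1/f]$, so their poles are bounded in terms of $n$. Hence $u^-\in\xi^\lambda L^+U^-\xi^{-\lambda}$, and $mu\,o=(u^-)^{-1}o$ lies in the right side.

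Conversely, let $mu=\xi^\lambda g\xi^{-\lambda}g'$ with $g,g'\in L^+G$. Let $v$ span the line $\det\mathfrak u\subset\bigwedge^{\dim U}\mathfrak g$. The vector $(mu)^{-1}v=\chi(m)^{-1}v$ has a pole of order $n$, and hence so does $\xi^{-\langle\chi,\lambda\rangle}\xi^\lambda g^{-1}v$. Every other weight $\chi'$ satisfies $\langle\chi-\chi',\lambda\rangle>n$. So $g^{-1}v$ is proportional to $v$ modulo $\xi$, which means that $g\in P$ modulo $\xi$. Thus $g\in L^+U^-\cdot L^+P$. As $\xi^\lambda L^+P\xi^{-\lambda}\subset L^+P$, we get $mu\,o\in LU^-o$.
\end{proof}

\begin{proposition}\label{prop:quasisplit}
There are functions $\gamma_M:\mathfrak B(M)\to\X$, for all Levi subgroups $M\subset G$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The Hecke operators $T_V$ on $\Bun_M$ preserve homogeneous sheaves.
\item For every parabolic subgroup of $M$, the Eisenstein functor preserves homogeneous sheaves.
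\item The functions are invariant under conjugation by $W$, and $\gamma_M(\s^\vee)=-\gamma_M(\s)$.
\end{enumerate}
\end{proposition}

By (F2), the last equation says that a sheaf is homogeneous if and only if its pairing with every homogeneous sheaf has $\X$-degree $0$. The same criterion holds on each stratum separately.

\begin{proof}
We use induction on the semisimple rank of $M$, treating all $M$ of the same rank together. To simplify notation, we write $G$ for the Levi subgroup under consideration until the last paragraph. On a non-basic stratum, (ii) and Lemma~\ref{lem:slopes}(ii) force the value of $\gamma=\gamma_G$: it is given by the function of the Harder--Narasimhan Levi. We take this as the definition there.

Call a sheaf \emph{standard of type $(P,\alpha)$} if it is of the form $\Eis_Pi_{c!}\sigma$, where $P\neq G$ is standard, $c$ is basic of slope $\alpha$, and $\sigma$ is homogeneous. We will use the following consequence of excision, transitivity and induction.
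\begin{enumerate}
\item[$(\ast)$] Let $P\neq G$ be standard, and let $\sigma$ be a homogeneous sheaf on $\Bun_M$ supported on finitely many strata. Then $\Eis_P\sigma$ is a finite extension of standard sheaves of types $(P',\alpha')$ with $P'\subset P$, where $\alpha'$ runs over the Harder--Narasimhan points of these strata of $\Bun_M$.
\end{enumerate}

\emph{Step 1: Straightening.} Call a type $(Q,\beta)$ \emph{reduced} if $\beta$ is dominant, or if $Q$ is maximal and $\beta$ is negative on the roots of its unipotent radical. We claim that a standard sheaf of type $(Q,\beta)$ is a finite extension of standard sheaves of reduced types $(Q',\beta')$ with $\beta'^+\leq\beta^+$.

Suppose that $(Q,\beta)$ is not reduced. Choose a simple relative root that is negative on $\beta$. Together with the Levi subgroup of $Q$, it generates a proper standard Levi subgroup $L$. First form the Eisenstein series to $\Bun_L$, which is homogeneous by induction. Then apply $(\ast)$. By Lemma~\ref{lem:slopes}(i) for $L$, the resulting slopes satisfy $\beta\leq\beta'$ and $\beta'^+\leq\beta^+$. Also $\beta'\neq\beta$, since $\beta'$ is dominant for $L$. So $\langle2\rho,\beta^+-\beta\rangle$ decreases, and the process stops.

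\emph{Step 2: Pairings of Eisenstein series.} We claim that $\pair AB$ has $\X$-degree $0$ whenever $A$ and $B$ are standard, of types $(P,\alpha)$ and $(Q,\beta)$. We use induction on
\[
d=\langle2\rho,\beta^+-\alpha\rangle,
\]
which lies in a discrete subgroup of $\mathbb Q$. If $d<0$, the supports are disjoint by Lemma~\ref{lem:slopes}(i).

Write $P=MU$ and $A=\Eis_P\sigma$. Choose $\lambda\in X_\ast(T_0)$ central in $M$ and very positive on the roots of $U$; how positive will depend only on $\alpha$ and $d$. Let $\sigma'$ be the translate of $\sigma$ by the central modification of type $\lambda$. This is a Hecke operator for $M$, so $A'=\Eis_P\sigma'$ is standard of type $(P,\alpha+\lambda)$. By Lemma~\ref{lem:slopes}(ii), $A'$ is a homogeneous sheaf on a single non-basic stratum.

Apply Lemma~\ref{lem:filtration} to $T_{1_{-\lambda}}A'$. The degrees $\theta$ that occur are of the form $-\lambda$ plus a sum of positive coroots. For $\theta=-\lambda$, the intersection of $\Gr_P^\theta$ with the Schubert cell is a single $L^+U$-orbit, lying over the central point $-\lambda$ of $\Gr_M$. So this graded piece is a shift of $A$. By $(\ast)$, the other graded pieces are extensions of standard sheaves of types $(P',\alpha')$, where $\alpha'$ is dominant for $M$ and $\langle2\rho_U,\alpha'\rangle>\langle2\rho_U,\alpha\rangle$. As $2\rho=2\rho_M+2\rho_U$, we get $\langle2\rho,\alpha'\rangle>\langle2\rho,\alpha\rangle$. By induction, these pieces pair with $B$ in $\X$-degree $0$. So it suffices to treat
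\[
\pair{T_{1_{-\lambda}}A'}B=\pair{A'}{T_{1_\lambda}B}.
\]

Now apply Lemma~\ref{lem:filtration} to $T_{1_\lambda}B$. The constant term of $1_\lambda$ is supported on modifications of Levi bundles whose type for $G$ is at most $\lambda$. By $(\ast)$, Lemma~\ref{lem:slopes}(iii) and Step 1, $T_{1_\lambda}B$ is a finite extension of standard sheaves $B'$ of reduced types $(Q',\beta')$ with $\beta'^+\leq\beta^++\lambda$. We consider $\pair{A'}{B'}$ for one of these.

If $\beta'$ is dominant, then $B'$ lives on a single stratum. If that stratum is non-basic, then $B'$ is homogeneous, by transitivity and induction. Either way, the pairing has $\X$-degree $0$.

Otherwise, by (iii) for proper Levi subgroups, we can conjugate and write $B'=\Eis_{P'^-}\tau$. Here $P'=M'U'$ is standard and maximal, and $\tau$ is a homogeneous sheaf on the semistable stratum of slope $\beta''=\beta'^+$. We may assume that the supports of $A'$ and $B'$ meet. Then
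\[
\alpha+\lambda\leq\beta''\qquad\text{and}\qquad\langle2\rho,\beta''-\alpha-\lambda\rangle\leq d.
\]
So $\beta''-\alpha-\lambda$ lies in a bounded set depending only on $d$. By the choice of $\lambda$, every root $a$ of $U$ satisfies
\begin{equation}\label{eq:deep}
\langle a,\beta''\rangle>n:=\langle\chi,\beta''-\alpha-\lambda\rangle\geq0,
\end{equation}
where $\chi=\det\mathfrak u$ as before. In particular $M'\subset M$. As $P'$ is maximal, $P'=P$.

Consider a bundle $\mathcal E$ with reductions to $P$ and $P^-$ whose Levi bundles are semistable, of slopes $\alpha+\lambda$ and $\beta''$ respectively. The vector bundle $\bigwedge^{\dim U}\mathfrak g_{\mathcal E}$ has a line subbundle of degree $\langle\chi,\alpha+\lambda\rangle$, from the first reduction. It has a quotient line bundle of degree $\langle\chi,\beta''\rangle$, from the second. By \eqref{eq:deep}, all slopes of the kernel of this quotient are less than $\langle\chi,\alpha+\lambda\rangle$. So the map between the two line bundles is nonzero. This map is the section defined by $f$, so our point lies in $\mathcal Z^n$. By base change,
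\[
\pair{A'}{B'}=\pair{\sigma'}{p_{1!}p_2^\ast\tau}.
\]
This has $\X$-degree $0$ by Lemma~\ref{lem:zastava} and the induction on the rank. The claim is proved.

\emph{Step 3: The basic strata.} Let $\mathscr E$ be the smallest subcategory that contains the standard sheaves and is closed under shifts and colimits. It contains $\Eis_P\sigma$ for all $P\neq G$ and all homogeneous $\sigma$. So it is stable under Hecke operators, by Lemma~\ref{lem:filtration}. It also contains $i_{b!}\sigma$ and $i_{b\sharp}\sigma$ for non-basic $b$ and homogeneous $\sigma$.

By Step 2, any two objects of $\mathscr E$ pair in $\X$-degree $0$. Hence the non-basic stalks of an object $A\in\mathscr E$ are homogeneous. By excision, it follows that $i_{b!}i_b^\ast A\in\mathscr E$ for every $b$. For a block $\s$ on a basic stratum and $n\in\X$, let $\mathscr E_{\s,n}\subset\D_\s$ consist of the objects that belong to $\mathscr E$ when placed in $\X$-degree $n$. We claim that one of the following holds:
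\begin{enumerate}[(a)]
\item There is exactly one $n$ with $\mathscr E_{\s,n}\neq0$. For this $n$ we have $\mathscr E_{\s,n}=\D_\s$ and $\mathscr E_{\s^\vee,-n}=\D_{\s^\vee}$.
\item The block $\s$ is supercuspidal, and $\mathscr E_{\s,n}=0$ for all $n$.
\end{enumerate}
By Step 2, (a) holds as soon as $\mathscr E_{\s,n}=\D_\s$ and $\mathscr E_{\s^\vee,n'}=\D_{\s^\vee}$ for some $n$ and $n'$. If $\s$ is not supercuspidal this is the case, because both blocks have parabolically induced generators. We then put $\gamma(\s)=n$.

By Step 1 and Lemma~\ref{lem:slopes}(ii), $\mathscr E$ is generated by the following compact objects: $i_{b!}\sigma$ and $i_{b\sharp}\sigma$ for $b$ non-basic and $\sigma$ compact and homogeneous, and the compact homogeneous objects of non-supercuspidal blocks on basic strata. By (F2), this collection is stable under $\mathbb D$. So $\mathbb D$ preserves the compact objects of $\mathscr E$.

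Now let $\s$ be a supercuspidal block of $J=G_b(E)$, and let $0\neq\sigma\in\mathscr E_{\s,n}$. Let $D$ be the maximal split quotient torus of $G$. Tensoring with the representation $\Lambda[D(E)/D(\mathcal O_E)]$, as in (F6), commutes with Eisenstein functors and preserves all Bernstein blocks. So it preserves $\mathscr E$. Hence $\mathscr E_{\s,n}$ contains
\[
\sigma\otimes\Lambda[J/J^1]=\cInd_{J^1}^J(\sigma|_{J^1}).
\]
This is a nonzero direct sum of shifts of projective generators, so $\mathscr E_{\s,n}=\D_\s$. Applying $\mathbb D$ gives $\mathscr E_{\s^\vee,-n}=\D_{\s^\vee}$. Thus (a) holds, and we again put $\gamma(\s)=n$.

\emph{Step 4: The remaining blocks.} Let $\Sigma$ be the set of blocks satisfying (b). It is stable under $\s\mapsto\s^\vee$. So far, $\mathscr E$ is exactly the category of homogeneous sheaves with no component in $\Sigma$. The sheaves $B$ with $\pair{\mathscr E}B=0$ are therefore those with $B_\s=0$ for all $\s\notin\Sigma$. As $\mathscr E$ is stable under Hecke operators and their transposes, this category $\mathcal C$ is also stable under Hecke operators. Corollary~\ref{cor:cuspidal} now defines $\gamma$ on $\Sigma$. Every homogeneous sheaf is an extension of an object of $\mathscr E$ and a homogeneous object of $\mathcal C$. So (i) and (ii) hold.

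It remains to arrange (iii), so we return to the original group and its Levi subgroups of the given rank. The finite group $W\times\{\pm1\}$ acts on families of functions $(\gamma_M)$, with $-1$ sending $\gamma$ to $\s\mapsto-\gamma(\s^\vee)$. Outside the sets $\Sigma$, our functions are determined by (ii) and are already invariant. Condition (i) is preserved by $W$. It is also preserved by $-1$, because the homogeneous sheaves for the new function are those that pair in $\X$-degree $0$ with the homogeneous sheaves for the old one, and Hecke operators are stable under transposition. As (i) is a system of equations $\gamma(\s')-\gamma(\s)=n$, we may replace our family by its average.
\end{proof}

\section{Synopsis}

We first remove the assumption that $G$ is quasisplit, and then pass from the numerical realization to the $\ell$-adic one.

\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
If $G$ is quasisplit, the function $\gamma_G$ of Proposition~\ref{prop:quasisplit} is a gauge. Indeed, $i_{b\sharp}=i_{b!}$ for basic $b$, and otherwise $i_{b\sharp}$ is an Eisenstein functor up to a shift and an unramified twist. If the centre of $G$ is a torus, then $G$ is the twist of its quasisplit form $G^\ast$ by a basic element \cite[Proposition 10.4]{Kot}. Then $\Bun_G\cong\Bun_{G^\ast}$, compatibly with strata and Hecke operators \cite[Section III.4]{FS}, and we are done again.

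In general, embed the centre of $G$ into a torus and push out. This gives an exact sequence $1\to G\to G'\to D\to1$, where $D$ and the centre of $G'$ are tori. By (F6), the smooth characters of $D(E)$ act on the nonempty set of gauges for $G'$. They act through the torsion group of characters of the maximal compact subgroup of $D(E)$. By averaging, every finite subgroup of this group fixes a gauge. A system of equations $\gamma(\s')-\gamma(\s)=n$ is solvable if all its finite subsystems are. So there is a gauge $\gamma'$ that is invariant under all these twists.

Let $b\in B(G)$ have image $b'\in B(G')$. Then $G_b(E)$ is the kernel of $G'_{b'}(E)\to D(E)$. For $n\in\X$, let $e_n$ be the idempotent in the Bernstein centre of $G'_{b'}(E)$ that cuts out the blocks with $\gamma'=n$. As a distribution, $e_n$ is unchanged by multiplication by characters of $D(E)$. So it is supported on $G_b(E)$, and defines an idempotent in the Bernstein centre of that group. Put $\gamma=n$ on the blocks cut out by this idempotent.

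Restriction then takes homogeneous representations to homogeneous ones. The restrictions generate all homogeneous representations under shifts and colimits, since $e_nC_c^\infty(G'_{b'}(E))$ restricts to a direct sum of copies of $e_nC_c^\infty(G_b(E))$. Write $\phi:\Bun_G=\Bun_{G'}\times_{\Bun_D}\ast\to\Bun_{G'}$. It follows that the homogeneous sheaves on $\Bun_G$ are generated by direct summands of the sheaves $\phi^\ast A$ with $A$ homogeneous.

Now $\Gr_G$ is a union of connected components of $\Gr_{G'}$. So base change gives $T_V\phi^\ast=\phi^\ast T_V$ for every representation $V$ of $\widehat G$, inflated to $\widehat{G'}$ on the right. Similarly, the pullback of the chart $\mathcal M_{b'}$ is the disjoint union of the charts $\mathcal M_b$ with $b\mapsto b'$. So $\phi^\ast i_{b'\sharp}\sigma=\bigoplus_bi_{b\sharp}(\sigma|_{G_b(E)})$. These two formulas show that $\gamma$ is a gauge.
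\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tilde r:\Mot\to\mathcal V$ be as in Proposition~\ref{prop:degeneration}, and choose a maximal pro-torus $\mathbb T\subset\Gamma$. Taking the fibre at $\epsilon$ and restricting to $\mathbb T$ gives a graded realization, with $\X=X^\ast(\mathbb T)_{\mathbb Q}$. Let $\gamma$ be a gauge for it.

For blocks $\s,\s'$, with $\s$ on the stratum $b$, and for $\sigma\in\D_\s$, consider
\[
\epsilon^\ast(T_Vi_{b\sharp}\sigma)_{\s'}.
\]
The group $\Gamma$ acts on this object, and $\mathbb T$ acts through the single weight $\gamma(\s')-\gamma(\s)$. Call $\s$ and $\s'$ linked if the object is nonzero for some $V$ and $\sigma$. A representation of a connected reductive group with only one weight is a sum of copies of a character. So for linked blocks, $\gamma(\s')-\gamma(\s)$ is a character of $\Gamma$, and $\Gamma$ acts through it. Subtract a constant from $\gamma$ on each class of the equivalence relation generated by linkage. We may then assume that each $\gamma(\s)$ is a character of $\Gamma$. Let $L_\s\in\mathcal V$ be the corresponding line bundle.

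Let $\mathcal C_0\subset\D_{\tilde r}(\Bun_G)$ be the full subcategory of sheaves $A$ such that $A_\s\in\D_\s\otimes L_\s$ for all $\s$. It is closed under shifts and colimits. For compact $\sigma\in\D_\s$, the sheaf
\[
T_Vi_{b\sharp}(\sigma\otimes L_\s)
\]
has compact stalks, so it lies in $\mathcal C_0$ by Lemma~\ref{lem:nakayama}. In particular, the objects $i_{b\sharp}(\sigma\otimes L_\s)$ lie in $\mathcal C_0$. By adjunction, they are compact generators of $\mathcal C_0$, they generate $\D_{\tilde r}(\Bun_G)$ as a $\mathcal V$-module, and the $\mathcal V$-valued Homs between them lie in $\D(\Lambda)\subset\mathcal V$. Hence
\[
\mathcal C_0\otimes_{\D(\Lambda)}\mathcal V\cong\D_{\tilde r}(\Bun_G).
\]
Moreover, $\mathcal C_0$ is stable under all $T_V$, and therefore under $\Perf(\Par_G)$ by (F5).

Taking fibres at $\epsilon$ and at $1$, we obtain $\Perf(\Par_G)$-linear equivalences
\[
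\D(\Bun_G,\Qb)\otimes_{\Qb}\Lambda\xleftarrow{\ \sim\ }\mathcal C_0\xrightarrow{\ \sim\ }\D(\Bun_G,\Qlb).
\]
They commute with $i_b^\ast$ and $i_{b!}$. On the block $\s$, the composite is given by tensoring with the line $L_\s|_1\otimes L_\s|_\epsilon^{-1}$. Choosing a basis of each of these lines identifies it with the identity.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:shtukas} and~\ref{cor:categorical}]
By \cite[Section IX.3]{FS}, the cohomology of $\mathrm{Sht}_K$ is $i_b^\ast T_Vi_{1!}\,\cInd_K^{G(E)}\Lambda$, functorially in $K$ and in Hecke correspondences. Here $V$ is the exterior tensor product of the representations attached to the $\mu_j$. The operator $T_V$, with its Weil--Deligne actions, is the action of a vector bundle on $\Par_G$ with its tautological Weil--Deligne actions. So the same formula in $\D(\Bun_G,\Qb)$ defines the required model.

The categorical conjecture asserts that the right adjoint of $F\mapsto F\ast i_{1!}W_\psi$, where $W_\psi$ is the Whittaker representation, identifies compact objects with coherent complexes of quasicompact support. By Theorem~\ref{thm:main}, this assertion is transported along any isomorphism $\Qlb\cong\overline{\mathbb Q}_{\ell'}$ that respects $\sqrt p$.
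\end{proof}

\begin{remark}\label{rem:real}
Theorem~\ref{thm:main} fails with $\Qb$ replaced by a subfield of $\mathbb R$, already for $G=\mathrm{GL}_2$. Let $B$ be the quaternion division algebra over $E$. Let $\rho$ be an irreducible two-dimensional representation of the dihedral group $B^\times/E^\times(1+\mathfrak p_B)$; it is defined over $\mathbb R$. Its Jacquet--Langlands transfer $\pi$ is isomorphic to its complex conjugate and has a line of new vectors, so it is also defined over $\mathbb R$. By non-abelian Lubin--Tate theory (see \cite[proof of Theorem IX.7.4]{FS}), the $W_E$-representation $\Hom(T_{\mathrm{std}}\rho,\pi)$ is the $L$-parameter of $\pi$, for the appropriate stratum. A real model as in the theorem would give this parameter a real form. But its image is a nonabelian finite subgroup of $\mathrm{SL}_2(\mathbb C)$, and such a group is not conjugate into $\mathrm{SL}_2(\mathbb R)$. This is a version of Serre's obstruction to a Weil cohomology with real coefficients.
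\end{remark}

\end{document}
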